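# Smooth endoscopic transfer for unitary symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Leslie's smooth transfer conjecture for the infinitesimal symmetric space of $(U(2n),U(n)\times U(n))$ over every $p$-adic field, and its analogue over $\mathbb R$. We show that transfer commutes with the Fourier transform, and deduce smooth transfer on the symmetric variety itself. The infinitesimal results, and the fundamental lemma, extend to $(U(2n+k),U(n)\times U(n+k))$ for all $k\ge0$.

## 1. Introduction

### 1.1 Previous results

Leslie [L1] introduced endoscopic data and transfer factors for the action of $U(n)\times U(n)$ on the tangent space of $U(2n)/U(n)\times U(n)$. He formulated a fundamental lemma and proved it for $n=2$. He also conjectured that every test function has a smooth transfer [L1, Conjecture 4.4].

He later proved the fundamental lemma in all ranks [L2], and on the symmetric variety [L3]. Fundamental lemmas for twisted forms are due to Leslie–Xiao–Zhang [LXZ] and Hameister–Leslie [HL].

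To my knowledge, the transfer conjecture has remained open. The best results treat functions supported in a non-singular open subset: see [L1, Proposition 4.5], its analogue on the variety in [L3], and the partial results for related comparisons in [LXZ]. We remove the support condition.

### 1.2 Definitions

Let $E/F$ be a quadratic extension of local fields of characteristic zero, so $F$ is $p$-adic or $\mathbb R$. Let $\eta$ be its quadratic character and $\psi$ a nontrivial additive character of $F$. Extend $|\cdot|=|\cdot|_F$ to $\overline F$, and put $\nu=\eta|\cdot|$.

For a Hermitian space $V$ of dimension $n$, put $\epsilon(V)=\eta(\det V)$. Let $\mathfrak h=\mathfrak h(V)$ be the space of self-adjoint operators. Scaling by a trace-zero element of $E$ identifies it with $\operatorname{Lie}U(V)$. The characteristic polynomial $\chi_x$ of $x\in\mathfrak h$ lies in the space $\mathfrak c_n$ of monic polynomials of degree $n$ over $F$. We write $D$ for the Weyl discriminant, and $\mathcal S$ for Schwartz–Bruhat spaces.

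If $x$ is regular, meaning that $\chi_x$ is separable, put
$$O(x,\phi)=\int_{U(V)/T_x}\phi(gxg^{-1})\,dg .$$
The centralizer $T_x$ is the norm-one group of $E[x]/F[x]$. We choose its Haar measure to depend only on the algebra $F[x]$, compatibly with products.

Fix $n=a+b$ and Hermitian spaces $V_a,V_b$ of dimensions $a,b$ and maximal Witt index. Put $\mathfrak h'=\mathfrak h(V_a)\times\mathfrak h(V_b)$ and $\mathfrak c'=\mathfrak c_a\times\mathfrak c_b$. For $(P,Q)\in\mathfrak c'$ let $R(P,Q)=\prod(\lambda-\mu)$, the product over roots $\lambda$ of $P$ and $\mu$ of $Q$. When $PQ$ is separable, define
$$O^\kappa(P,Q;\phi)=\nu(R(P,Q))\sum_{\chi_x=PQ}\epsilon(\ker Q(x))\,O(x,\phi),\tag{1}$$
$$SO(P,Q;\phi')=\sum_{\chi_{x_a}=P,\ \chi_{x_b}=Q}O((x_a,x_b),\phi').\tag{2}$$
The sums run over conjugacy classes in $\mathfrak h$ and $\mathfrak h'$. We write $\phi\leftrightarrow\phi'$ if (1) and (2) agree almost everywhere.

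Fix $k\ge0$ and a Hermitian space $W$ of dimension $m=n+k$. Put
$$M=\operatorname{Hom}_E(W,V),\qquad M'=\bigsqcup_{W_a,W_b}\operatorname{Hom}_E(W_a,V_a)\times\operatorname{Hom}_E(W_b,V_b),$$
where $W_a,W_b$ run over the isometry classes of dimensions $a+k$ and $b+k$.

For $f\in\mathcal S(M)$, let $\phi_f\in L^1(\mathfrak h)$ be the density of the push-forward of $f\,dX$ under $X\mapsto XX^*$. Over invertible elements this map is a submersion, and by Witt's theorem its nonempty fibres are $U(W)$-orbits. So if $XX^*$ is regular and invertible, $O(XX^*,\phi_f)$ is the integral of $f$ over the closed $U(V)\times U(W)$-orbit of $X$. Define $\phi_{f'}\in L^1(\mathfrak h')$ for $f'\in\mathcal S(M')$ in the same way.

We call $f'$ a **transfer** of $f$, written $f\leftrightarrow f'$, if $\phi_f\leftrightarrow\phi_{f'}$. By continuity of regular orbital integrals, the identity then holds whenever $PQ$ is separable and $P(0)Q(0)\neq0$.

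Finally put
$$\mathcal Ff(X)=\gamma^{-1}\int_M f(Y)\,\psi(\operatorname{tr}(XY^*+YX^*))\,dY,$$
where $dY$ is self-dual and $\gamma$ is the Weil index of $\psi(\operatorname{tr}XX^*)$. Define $\mathcal F$ likewise on each component of $M'$.

### 1.3 New results

**Theorem A.**

1. Every $f\in C_c^\infty(M)$ has a transfer in $C_c^\infty(M')$. Every $f\in\mathcal S(M)$ has a transfer in $\mathcal S(M')$.
2. If $f\leftrightarrow f'$, then $\mathcal Ff\leftrightarrow\mathcal Ff'$.

**Corollary.** Conjecture 4.4 of [L1] holds for every quadratic extension of $p$-adic fields, all Hermitian spaces, and every relative endoscopic datum.

*Proof.* Take $k=0$. Then $\phi_f(XX^*)=\int_{U(W)}f(Xh)\,dh$ for a suitable Haar measure, which is Leslie's $r_!f$. He uses $-XX^*$; this amounts to negating the forms on $W,W_a,W_b$.

His character $\kappa$ is the product of the signs attached to the irreducible factors of $Q$. It therefore compares the determinants of $\ker Q(x)$ and $V_b$, and his transfer factor is $\epsilon(V_b)\epsilon(\ker Q(x))\nu(R(P,Q))$. Up to the constant $\epsilon(V_b)$, expression (1) is his $\Delta_{rel}\mathrm{RO}^\kappa$ when a matching element exists, and is zero otherwise. As usual, transfer identities are imposed where $PQ$ is separable.

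If $XX^*$ is invertible for some $X\in\operatorname{Hom}(W_a,V_a)$, then $\eta(\det XX^*)=\epsilon(V_a)\epsilon(W_a)$. For $p$-adic $F$ this determines $W_a$. So only one component of $M'$ contributes at each $(P,Q)$, and the components of $f'$ are the required functions $f_{\alpha,\beta}$. ∎

**Theorem B.** Every $f\in C_c^\infty$ on the symmetric variety $U(2n)/U(n)\times U(n)$ has a smooth, compactly supported endoscopic transfer. The precise statement is in §7.

**Theorem C.** Let $E/F$ be an unramified extension of $p$-adic fields, $p$ odd. Suppose $V,W,V_a,V_b$ contain self-dual lattices, and give hyperspecial subgroups volume one. Let $\phi_n$ be the push-forward of $\mathbf 1_{\operatorname{Hom}(\Lambda_W,\Lambda_V)}$ for self-dual lattices of ranks $n+k$ and $n$, scaled so that $\phi_n(1)=1$. Then $\phi_n\leftrightarrow\phi_a\otimes\phi_b$.

For $k=0$, Theorem C is the theorem of [L2]; the new cases are $k>0$. Local fields of positive characteristic, which [L1] also allows, are not treated here.

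*Remark.* Over $\mathbb R$, the sum over the components of $M'$ cannot be replaced by each single term. Take $k=0$, $a=n=3$, $V=V_a$ of signature $(2,1)$, $W$ of signature $(1,2)$, and $W_a$ positive definite. Let $P\to(t-1)^2(t+1)$ through polynomials with distinct real roots. These occur in $\operatorname{Hom}(W_a,V_a)$, where orbital integrals stay bounded because $X\mapsto X^*X$ reduces them to the compact group $U(W_a)$. On $M$ they descend to elliptic orbital integrals on $\mathfrak u(1,1)$, which can be unbounded.

### 1.4 Method

The function $\phi_f$ is singular along $\det=0$. Its Fourier transform, however, extends to a smooth section of a line bundle on the Lagrangian Grassmannian of $V\oplus V$. The group $SL_2(F)$ acts on these sections by Möbius transformations, and the resultant in (1) makes this action compatible with transfer.

A Möbius transformation moves any given set of eigenvalues away from infinity. This reduces the transfer of sections to ordinary endoscopic transfer. We then invert the Fourier transform. The proofs of Theorems A and B do not use the relative fundamental lemma.

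## 2. Results used

Here $G$ is the group of $F$-points of a connected reductive group, and $\mathfrak g$ is its Lie algebra, with a nondegenerate invariant form. On $\mathfrak h$ and $\mathfrak h'$ we use $\operatorname{tr}(xy)$. We write $\hat\varphi$ for the Fourier transform with self-dual measure, and $\check\varphi$ for its inverse.

**(E) Ordinary endoscopy.**

1. Every $\varphi\in C_c^\infty(\mathfrak h)$ satisfies $\varphi\leftrightarrow\varphi'$ for some $\varphi'\in C_c^\infty(\mathfrak h')$.
2. There is a constant $c\ne0$ such that $\varphi\leftrightarrow\varphi'$ implies $\check\varphi\leftrightarrow c\,\check\varphi'$, for all Schwartz functions $\varphi,\varphi'$.
3. For quasi-split $G$, the Fourier transform preserves the space of Schwartz functions on $\mathfrak g$ whose stable orbital integrals vanish.

For $p$-adic $F$ these are due to Waldspurger [W2], using [LN] and [W3]; see also [X]. For $F=\mathbb R$ see Chen–Luo [CL], where (E1) is deduced from work of Shelstad and Bouaziz. They also hold for products of endoscopic data.

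**(Q) Quasi-characters.** Call $\theta$ a *test class function* on $\mathfrak g$ if it is smooth, invariant, and supported on the conjugates of a compact set of regular semisimple elements. Then $\hat\theta$ is a function, smooth on the regular set, and $|D|^{1/2}\hat\theta$ is bounded and rapidly decreasing on each Cartan subalgebra. This is a special case of the fact that the Fourier transform preserves Schwartz quasi-characters [B1, §§4.1–4.2].

**(S) Harish-Chandra's Schwartz space.** Let $\varphi\in\mathcal C(G)$. Then $|D|^{1/2}O(\cdot,|\varphi|)$ is finite on the regular set and locally bounded on each maximal torus. Let $\beta$ be a smooth invariant function whose support meets each maximal torus in a compact set. Then
$$\beta\, O(\cdot,\varphi)=O(\cdot,\varphi_0)\quad\text{for some }\varphi_0\in C_c^\infty(G).$$

For $F=\mathbb R$, the bound is Harish-Chandra's. He also showed that $O(\cdot,\varphi)$ satisfies the smoothness and jump conditions [HC], and multiplication by $\beta$ preserves them. Together with compact support, these conditions characterize orbital integrals of $C_c^\infty$ functions [Bo].

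For $p$-adic $F$, see [C2] for convergence. The function $\varphi$ is bi-invariant under a compact open subgroup $K$. By Howe's conjecture [C1], the functions $\beta\,O(\cdot,\varphi_1)$ with $\varphi_1\in C_c(K\backslash G/K)$ form a finite-dimensional space. This space is closed under pointwise limits, so truncating $\varphi$ gives the second assertion. Applying it to $|\varphi|$ gives the bound.

**Convention.** Sections 3–6 apply without change to finite products of the spaces considered. In a product, $SL_2(F)$ acts diagonally, and $\chi_y$ and $D(y)$ are the products over the factors. We use this for $\mathfrak h'$ throughout, and for a product of two endoscopic data in §7.

## 3. The degenerate principal series

Give $V\oplus V$ the skew-Hermitian form $\langle v_1,w_2\rangle-\langle v_2,w_1\rangle$, and let $\mathbb G$ be its unitary group. A *frame* is a pair $(A,B)\in\operatorname{End}(V)^2$ with $\ker A\cap\ker B=0$ and $A^*B=B^*A$. Frames modulo the right action of $GL(V)$ form the Lagrangian Grassmannian, which is compact and homogeneous under $\mathbb G$.

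Extend $\eta$ to a unitary character of $E^\times$, and extend $\nu$ accordingly. Let $I=I_m$ be the space of smooth functions on frames such that
$$\Phi(Ah,Bh)=\nu(\det h)^{-m}\,\Phi(A,B)\qquad(h\in GL(V)).$$
This is a degenerate principal series of $\mathbb G$. The frames $(1,y)$, $y\in\mathfrak h$, give an open cell of full measure. We identify $\Phi$ with the function $\Phi(y)=\Phi(1,y)$. Thus $C_c^\infty(\mathfrak h)\subset I$.

Let $I'$ be the corresponding space for $\mathfrak h'$, defined on a product of two Grassmannians with weights $a+k$ and $b+k$.

For $f\in\mathcal S(M)$ put
$$\Phi_f(y)=\hat\phi_f(y)=\int_Mf(X)\,\psi(\operatorname{tr}yXX^*)\,dX .$$
Up to a constant, this is the Siegel–Weil section of $f$ restricted to the open cell. So $\Phi_f\in I$, and $f\mapsto\Phi_f$ is a continuous intertwining map from the Weil representation of $\mathbb G$ to $I$ (see [KS], [LZ]). This holds for $W$ of any dimension $m$.

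The next lemma is known from the structure theory in [KS] and [LZ]. We include a short proof.

**Lemma 1.** If $m\ge n$, the map $\bigoplus_{\dim W=m}\mathcal S(\operatorname{Hom}(W,V))\to I_m$ is surjective. In particular, every element of $I'$ equals $\Phi_{f'}$ for some $f'\in\mathcal S(M')$.

*Proof.* First let $m=n$. Then $I_n$ is unitarily induced, with norm that of $L^2(\mathfrak h)$. Every invertible $x\in\mathfrak h$ equals $XX^*$ for some $W$, and the map is submersive there. So the image contains the Fourier transforms of all $C_c^\infty$ functions supported on invertible elements. It is therefore dense in $L^2(\mathfrak h)$.

The image is a subrepresentation and $I_n$ is admissible, so the image contains all $K$-finite vectors, for $K$ a maximal compact subgroup of $\mathbb G$. This settles the $p$-adic case. Over $\mathbb R$ the image is also closed, by the Casselman–Wallach theorem [Wl, Chapter 11].

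Now let $m=n+k$, and fix $W_0$ of dimension $k$. The sections in $I_k$ coming from $W_0$ form a nonzero $\mathbb G$-stable space, so they have no common zero. Choose finitely many of them, $\Psi_i$, and a smooth partition of unity $\rho_i$ on the Grassmannian with $\Psi_i\neq0$ on $\operatorname{supp}\rho_i$. For $\Phi\in I_m$,
$$\Phi=\sum_i(\rho_i\Phi/\Psi_i)\,\Psi_i,\qquad \rho_i\Phi/\Psi_i\in I_n .$$
Since $\Phi_{f_1\otimes f_0}=\Phi_{f_1}\Phi_{f_0}$ for $W=W_1\oplus W_0$, the lemma follows. ∎

For $g=(g_{ij})\in SL_2(F)$ put $(\Phi|g)(A,B)=\Phi(g_{21}B+g_{22}A,\ g_{11}B+g_{12}A)$. This is a right action on $I$. With $gy=(g_{11}y+g_{12})(g_{21}y+g_{22})^{-1}$, it reads
$$(\Phi|g)(y)=\nu(\det(g_{21}y+g_{22}))^{-m}\,\Phi(gy).$$

For a monic polynomial $P$, put $j(g,P)=\prod_{P(\lambda)=0}(g_{21}\lambda+g_{22})$. If this is nonzero, let $gP$ be the monic polynomial with roots $g\lambda$. The map $y\mapsto gy$ commutes with conjugation, and $F[gy]=F[y]$. Hence
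$$O(y,\Phi|g)=\nu(j(g,\chi_y))^{-m}\,O(gy,\Phi).\tag{3}$$

View $\mathfrak c_n$ as the set of effective divisors of degree $n$ on $\mathbb P^1$ that avoid $\infty$. It is open in the compact space $\mathbb P^n(F)$ of all effective divisors of degree $n$. Choose $g_0,\dots,g_n\in SL_2(F)$ with the points $g_i^{-1}\infty$ distinct. The sets $g_i^{-1}\mathfrak c_n$ cover $\mathbb P^n(F)$, so there are $\alpha_i\in C_c^\infty(\mathfrak c_n)$ with
$$\sum_i\alpha_i(g_iP)=1.\tag{4}$$

## 4. Transfer for the degenerate principal series

Put $\|P\|=\prod_{P(\lambda)=0}\max(1,|\lambda|)$.

**Lemma 2.** Let $\Phi\in I$.

1. For regular $y$, we have $|D(y)|^{1/2}\,O(y,|\Phi|)\ll\|\chi_y\|^{-1}$.
2. For each $\alpha\in C_c^\infty(\mathfrak c_n)$ there is $\varphi\in C_c^\infty(\mathfrak h)$ with $O(y,\varphi)=\alpha(\chi_y)\,O(y,\Phi)$ for all regular $y$.

*Proof.* We use the embedding of the doubling method of Piatetski-Shapiro and Rallis. Let $G=U(V)$ and $\tau\in E\setminus F$. For $u\in G$ put
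$$\Phi_\tau(u)=\Phi(u-1,\ \tau u-\bar\tau).$$

*Step 1: $\Phi_\tau\in\mathcal C(G)$.* In the coordinates $(v_2-\bar\tau v_1,\ v_2-\tau v_1)$, the form on $V\oplus V$ is a multiple of that of $V\oplus(-V)$, and the frame above is $(\tau-\bar\tau)(u,1)$. This embeds $G\times G$ in $\mathbb G$. Its action on $I$ induces left and right translation on $\Phi_\tau$, up to a unitary character.

So in the $p$-adic case $\Phi_\tau$ is bi-invariant under an open subgroup. In the real case its left and right derivatives have the form $\Psi_\tau$ with $\Psi\in I$. It remains to bound $\Phi_\tau$ itself.

By compactness of the Grassmannian, $|\Phi|$ is bounded by a constant times the $(-m)$-th power of the largest absolute value of an $n\times n$ minor of the frame. By the Cartan decomposition, $u=c_1tc_2$ with $c_1,c_2$ in a fixed compact set and
$$t=\operatorname{diag}(t_1,\dots,t_\ell,1,\dots,1,t_\ell^{-1},\dots,t_1^{-1}),\qquad t_i\in F^\times,\quad|t_1|\ge\dots\ge|t_\ell|\ge1 .$$
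Therefore $|\Phi_\tau(u)|\ll\prod_i|t_i|^{-m}$. With $\delta_0$ the modulus character of a minimal parabolic subgroup, Harish-Chandra's function satisfies
$$\Xi(u)\gg\delta_0(t)^{-1/2}=\prod_i|t_i|^{-(n+1-2i)}.$$
Since $m\ge n$, we get $|\Phi_\tau(u)|\ll|t_1|^{-1}\,\Xi(u)$. This proves Step 1. (For compact $G$ no estimate is needed.)

*Step 2: proof of (2).* By a partition of unity, we may assume there is one $\tau$ with $P(\tau)\ne0$ for all $P\in\operatorname{supp}\alpha$. The map
$$u\mapsto y=(\tau u-\bar\tau)(u-1)^{-1}$$
is an equivariant isomorphism from $\{\det(u-1)\ne0\}\subset G$ onto $\{\det(y-\tau)\neq0\}\subset\mathfrak h$. Under it,
$$\alpha(\chi_y)\Phi(y)=\beta(u)\Phi_\tau(u),\qquad \beta(u)=\alpha(\chi_y)\,\nu(\det(u-1))^m .$$
Extended by zero, $\beta$ satisfies the hypothesis of (S). Take the function $\varphi_0$ given by (S). Multiply it by $\tilde\alpha(\chi_y)$, where $\tilde\alpha\in C_c^\infty(\{P(\tau)\ne0\})$ equals $1$ on $\operatorname{supp}\alpha$, and transport it to $\mathfrak h$. This proves (2). The bound in (S) also shows that the left side of (1) is bounded when $\chi_y$ stays in a compact set.

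*Step 3: proof of (1).* By (4), $g_i\chi_y\in\operatorname{supp}\alpha_i$ for some $i$. Put $j=j(g_i,\chi_y)$. The roots of $g_i\chi_y$ are bounded, so $|j|\asymp\|\chi_y\|$. Also $|D(g_iy)|^{1/2}=|j|^{1-n}|D(y)|^{1/2}$. As in (3),
$$|D(y)|^{1/2}O(y,|\Phi|)=|j|^{-k-1}\,|D(g_iy)|^{1/2}\,O\big(g_iy,\ \big|(\Phi|g_i^{-1})\big|\big).$$
By Step 2, this is $\ll\|\chi_y\|^{-k-1}$. ∎

**Lemma 3.** If $\Phi\in I$, $\Phi'\in I'$ and $\Phi\leftrightarrow\Phi'$, then $\Phi|g\leftrightarrow\Phi'|g$ for all $g\in SL_2(F)$.

*Proof.* We have $g\lambda-g\mu=(\lambda-\mu)(g_{21}\lambda+g_{22})^{-1}(g_{21}\mu+g_{22})^{-1}$. Hence
$$R(P,Q)=j(g,P)^{b}\,j(g,Q)^{a}\,R(gP,gQ).$$
The map $y\mapsto gy$ is a bijection from the classes over $PQ$ to those over $gP\cdot gQ$, and $\ker Q(y)=\ker (gQ)(gy)$. Since $m-b=a+k$ and $m-a=b+k$, formula (3) gives
$$O^\kappa(P,Q;\Phi|g)=\nu(j(g,P))^{-(a+k)}\,\nu(j(g,Q))^{-(b+k)}\,O^\kappa(gP,gQ;\Phi).$$
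By (3) for $I'$, the function $SO(P,Q;\Phi'|g)$ transforms by the same factor. ∎

**Proposition 4.** For every $\Phi\in I$ there is $\Phi'\in I'$ with $\Phi\leftrightarrow\Phi'$.

*Proof.* By Lemma 2, choose $\varphi_i\in C_c^\infty(\mathfrak h)$ with $O(y,\varphi_i)=\alpha_i(\chi_y)\,O(y,\Phi|g_i^{-1})$. By (3),
$$O(y,\varphi_i|g_i)=\alpha_i(g_i\chi_y)\,O(y,\Phi)$$
almost everywhere. By (4), $\Phi$ and $\sum_i\varphi_i|g_i$ have the same orbital integrals.

By (E1), choose $\varphi_i'\in C_c^\infty(\mathfrak h')\subset I'$ with $\varphi_i\leftrightarrow\varphi_i'$. By Lemma 3, $\Phi'=\sum_i\varphi_i'|g_i$ works. ∎

## 5. Existence of transfer

Choose $\rho_j\in C_c^\infty(\mathfrak c_n)$ with $0\le\rho_j\le1$ and $\rho_j\to1$ pointwise.

**Lemma 5.** Let $f\in\mathcal S(M)$, and let $\varphi_j\in C_c^\infty(\mathfrak h)$ satisfy $O(y,\varphi_j)=\rho_j(\chi_y)\,O(y,\Phi_f)$. Then for every test class function $\theta$,
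$$\int_{\mathfrak h}\check\varphi_j\,\theta\longrightarrow\int_{\mathfrak h}\phi_f\,\theta .$$

*Proof.* By (Q), Lemma 2(1) and the Weyl integration formula, $\Phi_f\check\theta$ is integrable.

Let $\delta_i\in C_c^\infty(\mathfrak h)$ be a nonnegative approximate identity. All moments of $|\phi_f|$ are finite, and $\phi_f$ has compact support when $F$ is $p$-adic. So $\phi_f*\delta_i$ is a Schwartz function, and
$$\int(\phi_f*\delta_i)\,\theta=\int\Phi_f\,\hat\delta_i\,\check\theta .$$
On the left, $\theta$ is bounded and $\phi_f*\delta_i\to\phi_f$ in $L^1$. On the right, dominated convergence applies. Thus $\int\phi_f\theta=\int\Phi_f\check\theta$.

The Weyl integration formula and dominated convergence now give
$$\int\check\varphi_j\theta=\int\varphi_j\check\theta=\int\rho_j(\chi_y)\,\Phi_f(y)\check\theta(y)\,dy\longrightarrow\int\Phi_f\check\theta .\qquad∎$$

**Proposition 6.** If $\Phi_f\leftrightarrow\Phi_{f'}$, then $f\leftrightarrow cf'$.

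*Proof.* By Lemma 2, choose $\varphi_j$ for $\Phi_f$ and $\varphi_j'$ for $\Phi_{f'}$ as in Lemma 5. Both (1) and (2) get multiplied by $\rho_j(PQ)$, so $\varphi_j\leftrightarrow\varphi_j'$. By (E2), $\check\varphi_j\leftrightarrow c\,\check\varphi_j'$.

Let $u\in C_c^\infty(\mathfrak c')$ be supported where $PQ$ is separable. Over the separable polynomials, both $\mathfrak c'$ and the space of conjugacy classes are finite coverings of $\mathfrak c_n$, and the weights in (1) are smooth. So the Weyl integration formula gives test class functions $\theta,\theta'$ such that, for all integrable $\phi,\phi'$,
$$\int_{\mathfrak c'}u\,O^\kappa(\cdot\,;\phi)=\int_{\mathfrak h}\phi\,\theta,\qquad\int_{\mathfrak c'}u\,SO(\cdot\,;\phi')=\int_{\mathfrak h'}\phi'\theta' .$$
We have $\int\check\varphi_j\theta=c\int\check\varphi_j'\theta'$. Lemma 5 gives $\int\phi_f\theta=c\int\phi_{f'}\theta'$. Since $u$ is arbitrary, $\phi_f\leftrightarrow c\,\phi_{f'}$. ∎

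**Proof of Theorem A(1).** Let $f\in\mathcal S(M)$. By Proposition 4, $\Phi_f\leftrightarrow\Phi'$ for some $\Phi'\in I'$. By Lemma 1, $\Phi'=\Phi_{f_1}$ with $f_1\in\mathcal S(M')$. By Proposition 6, $f'=cf_1$ is a transfer of $f$. This completes the proof for $p$-adic $F$, and for real Schwartz functions.

Now let $F=\mathbb R$ and $f\in C_c^\infty(M)$. Then $O^\kappa(\cdot\,;\phi_f)$ has bounded support. Let $\pi:M'\to\mathfrak c'$ be the characteristic polynomial map. Multiplying $f'$ by the pull-back of a cutoff function, we may assume that $\operatorname{supp}f'\subset\pi^{-1}(C)$ with $C$ compact.

Work on one component of $M'$, with acting group $H'$. There $\pi$ is the invariant-theoretic quotient. The closure of every orbit contains a minimal vector, and $\pi$ is proper on the set of minimal vectors [RS]. So $\pi^{-1}(C)\subset H'U$ for some open ball $U$, and $f'$ is a Schwartz function on the open semialgebraic set $H'U$.

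The action map $H'\times U\to H'U$ is a surjective Nash submersion. Integration along its fibres is therefore surjective on Schwartz spaces [AG, Appendix B]. Thus
$$f'(X)=\int_{H'}\tilde f(h,h^{-1}X)\,dh\quad\text{for some }\tilde f\in\mathcal S(H'\times U).$$
The function $f''(X)=\int_{H'}\tilde f(h,X)\,dh$ is smooth and supported in $\overline U$. It has the same integral as $f'$ against every bounded invariant function, hence the same orbital integrals. ∎

## 6. Compatibility with the Fourier transform

We need the converse of Proposition 6. Let $G$ be quasi-split. Let $\Sigma$ be the space of regular semisimple stable classes in $\mathfrak g$, and put $S\varphi=|D|^{1/2}SO(\cdot,\varphi)$. Call a function *stable* if it is constant on these classes. For stable $\theta$, the Weyl integration formula reads
$$\int_{\mathfrak g}\varphi\,\theta=\int_\Sigma S\varphi\cdot|D|^{1/2}\theta ,$$
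where the measure on $\Sigma$ comes from Haar measures on finitely many Cartan subalgebras. By (E3), if a test class function $\theta$ is stable, then so are $\hat\theta$ and $\check\theta$.

**Lemma 7.** Let $\sigma\in L^2(\Sigma)$ and $\varphi_j\in\mathcal S(\mathfrak g)$. Suppose that $|S\varphi_j|\le|\sigma|$ and $S\varphi_j\to\sigma$ almost everywhere. Suppose also that $S\check\varphi_j\to0$ as distributions on an open subset of $\Sigma$ of full measure. Then $\sigma=0$.

*Proof.* We use induction on $\dim G$.

*Step 1: reduction to elliptic classes.* The constant term along a parabolic subgroup commutes with the Fourier transform. Its effect on $S\varphi$ is restriction to the Levi subalgebra. So the hypotheses pass to every proper Levi subgroup, and $\sigma$ vanishes outside the elliptic part $\Sigma_e$ by induction. Hence each $S\varphi_j$ vanishes outside $\Sigma_e$. By (E3) for the Levi subgroups, so does each $S\check\varphi_j$.

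*Step 2: an $L^2$ estimate.* For stable $\theta$, let $\|\theta\|_e$ be the norm of $|D|^{1/2}\theta$ in $L^2(\Sigma_e)$. We claim that stable test class functions with elliptic support satisfy
$$\|\check\theta\|_e\le C\,\|\theta\|_e .\tag{5}$$
This is the simplest case of the local trace formula [W1].

Let $Z$ be the split centre of $G$. Write $\theta(x)=\int_{G/Z}\varphi(gxg^{-1})\,dg$, with $\varphi\in C_c^\infty$ supported in the regular elliptic set. The proper constant terms of $\varphi$ vanish, so the non-elliptic orbital integrals of $\check\varphi$ vanish. Pairing with test functions on the regular elliptic set shows that, on that set,
$$\check\theta(y)=\int_{G/Z}\check\varphi(gyg^{-1})\,dg.$$
Apply the Weyl integration formula to $\int\theta\,\bar\varphi=\int\check\theta\,\overline{\check\varphi}$. The two sides become the integrals of $|D||\theta|^2$ and $|D||\check\theta|^2$ over the elliptic conjugacy classes, each weighted by $\operatorname{vol}(T_x/Z)^{-1}$. There are finitely many classes of tori, so (5) follows.

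*Step 3: conclusion.* For $\theta$ as in (5),
$$\Big|\int\check\varphi_j\theta\Big|=\Big|\int\varphi_j\check\theta\Big|\le C\,\|\sigma\|_{2}\,\|\theta\|_e .$$
So $S\check\varphi_j$ is bounded in $L^2(\Sigma)$. By the last hypothesis, it tends weakly to $0$ in $L^2(\Sigma)$.

For any stable test class function $\theta$, (Q) gives $|D|^{1/2}\hat\theta\in L^2(\Sigma)$. Therefore
$$\int_\Sigma\sigma\,|D|^{1/2}\theta=\lim_j\int\varphi_j\theta=\lim_j\int\check\varphi_j\hat\theta=0 .$$
Hence $\sigma=0$. ∎

**Proposition 8.** We have $\Phi_f\leftrightarrow\Phi_{f'}$ if and only if $f\leftrightarrow cf'$.

*Proof.* One direction is Proposition 6. Suppose $f\leftrightarrow cf'$. By Proposition 4 and Lemma 1, choose $f_1$ with $\Phi_f\leftrightarrow\Phi_{f_1}$, and put $h=f'-f_1$. By Proposition 6, $S\phi_h=0$.

The function $\sigma=S\Phi_h$ lies in $L^2$ by Lemma 2(1). Indeed, a Cartan subspace of $\mathfrak h'$ is a product of fields $F_i$, and on it $\|\chi_y\|=\prod_i\max(1,|y_i|_{F_i})$.

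By Lemma 5 for $h$, the hypotheses of Lemma 7 hold. So $S\Phi_h=0$, and $\Phi_f\leftrightarrow\Phi_{f'}$. ∎

**Proof of Theorem A(2).** Let $y\in\mathfrak h$ be invertible. Multiplication by $y$ on $M$ has $F$-determinant $(\det y)^{2m}$. The Weil index of a Hermitian form of given dimension is proportional to $\eta$ of its determinant. So the Weil index of $\psi(\operatorname{tr}yXX^*)$ is $\eta(\det y)^m\gamma$. Weil's formula for the Fourier transform of a quadratic character [We] gives
$$\Phi_{\mathcal Ff}(y)=\nu(\det y)^{-m}\,\Phi_f(-y^{-1})=(\Phi_f|w)(y),\qquad w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\tag{6}$$
The same holds on $M'$. The result follows from Proposition 8 and Lemma 3. ∎

## 7. The symmetric variety

Let $k=0$, $H=U(V)\times U(W)$ and $\iota=1_V\oplus(-1_W)$. The $F$-points of the symmetric variety are
$$\mathcal Q(V,W)=\{s\in U(V\oplus W):\ \iota s\iota=s^{-1},\ \operatorname{tr}(s\iota)=0\}.$$
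Write $\frac12(s+s^{-1})=z_s\oplus z_s'$, with $z_s\in\mathfrak h(V)$ and $z'_s\in\mathfrak h(W)$. The map $s\mapsto z_s$ is the contraction map of [L3].

For $X\in M$ put $Y=\begin{pmatrix}0&X\\-X^*&0\end{pmatrix}$. The two Cayley maps $X\mapsto s=\pm(1+Y)(1-Y)^{-1}$ are $H$-equivariant isomorphisms from $\{\det(1+XX^*)\ne0\}$ onto the open sets $\mathcal Q^\pm=\{\det(s\pm1)\ne0\}$. Under them,
$$z_s=\pm(1-XX^*)(1+XX^*)^{-1},\tag{7}$$
and $z'_s$ is given by the same formula with $X^*X$. By Zariski density, $z_s$ and $z_s'$ always have the same characteristic polynomial. Also $\mathcal Q^\pm=\{\det(z_s\pm1)\ne0\}$.

The element $s$ is regular semisimple when $\chi_{z_s}$ is separable and has no root $\pm1$. Its stabilizer is then isomorphic to $T_{z_s}$. Define $O^\kappa(P,Q;f)$ by (1), summing over the $H$-orbits with $\chi_{z_s}=PQ$ and using the sign $\epsilon(\ker Q(z_s))$. Define $SO$ as in (2) on
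$$\mathcal Q'=\bigsqcup_{W_a,W_b}\mathcal Q(V_a,W_a)\times\mathcal Q(V_b,W_b).$$
For $p$-adic $F$, only one component contributes at each $(P,Q)$, as in the Corollary.

**Theorem B.** For every $f\in C_c^\infty(\mathcal Q(V,W))$ there is $f'\in C_c^\infty(\mathcal Q')$ such that $O^\kappa(P,Q;f)=SO(P,Q;f')$ whenever $PQ$ is separable and has no root $\pm1$.

*Proof.* The functions $SO(\cdot\,;f')$ form a $C^\infty(\mathfrak c')$-module, and $O^\kappa(\cdot\,;f)$ has bounded support. By a partition of unity, it suffices to find $f'$ that works near a given $(P_0,Q_0)\in\mathfrak c'$.

Write $P_0=P_0^+P_0^-$, where $P_0^-$ is a power of $t+1$ and $P_0^+(-1)\neq0$. Factor $Q_0$ in the same way. By the inverse function theorem, nearby polynomials factor uniquely and smoothly as $P=P^+P^-$ and $Q=Q^+Q^-$. Likewise, a small neighbourhood $\Omega$ of $P_0Q_0$ is a product $\Omega^+\times\Omega^-$. Shrink it so that members of $\Omega^+$ are coprime to members of $\Omega^-$, and members of $\Omega^\pm$ do not vanish at $\mp1$.

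Suppose $\chi_{z_s}\in\Omega$. The factorization splits $V\oplus W$ into two orthogonal spectral subspaces for $z_s\oplus z_s'$, both stable under $s$ and $\iota$. So $V=V^+\oplus V^-$, $W=W^+\oplus W^-$ and $s=s^+\oplus s^-$, with $s^\pm\in\mathcal Q^\pm(V^\pm,W^\pm)$. Writing subscripts for inverse images, Witt's theorem gives
$$\mathcal Q(V,W)_\Omega=\bigsqcup\ H\times^{H^+\times H^-}\Big(\mathcal Q^+(V^+,W^+)_{\Omega^+}\times\mathcal Q^-(V^-,W^-)_{\Omega^-}\Big).\tag{8}$$
Here $H^\pm=U(V^\pm)\times U(W^\pm)$, and the union runs over the finitely many isometry types of decompositions.

All these groups are unimodular. By integration along fibres, the orbital integrals of test functions on each piece of (8) are exactly the $H^+\times H^-$-orbital integrals of test functions on the product in parentheses.

The sign $\epsilon(\ker Q(z_s))$ is the product of the signs for $s^+$ and $s^-$. The ratio of $\nu(R(P,Q))$ to $\nu(R(P^+,Q^+))\,\nu(R(P^-,Q^-))$ is smooth and nonzero near $(P_0,Q_0)$. As in Lemma 3, the Möbius substitutions (7) change the last two factors by smooth nonzero functions.

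So near $(P_0,Q_0)$, the function $O^\kappa(\cdot\,;f)$ is a finite sum of smooth multiples of $\kappa$-orbital integrals of test functions on the spaces
$$\operatorname{Hom}(W^+,V^+)\times\operatorname{Hom}(W^-,V^-).$$

Choose orthogonal decompositions $V_a=V_a^+\oplus V_a^-$ and $V_b=V_b^+\oplus V_b^-$, of dimensions $\deg P^\pm$ and $\deg Q^\pm$, with every summand of maximal Witt index. This is possible: distribute the hyperbolic planes, splitting one into two lines if both dimensions are odd.

Apply Theorem A(1) to the product of the two endoscopic data. Cut off the resulting functions near the relevant point of the base, and transport them by the Cayley maps. Then use (8) for each $\mathcal Q(V_a,W_a)$ and $\mathcal Q(V_b,W_b)$, taking zero on the pieces given by other decompositions of $V_a$ and $V_b$. After multiplying by the smooth factors above and summing, we obtain the required $f'$. ∎

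## 8. Proof of Theorem C

We follow the method Beuzart-Plessis used for the Jacquet–Rallis fundamental lemma [B2]. Take $\psi$ unramified, let $\varpi$ be a uniformizer of $F$, and use induction on $n$, the case $n=0$ being trivial. Both sides vanish unless $PQ$ has integral coefficients.

*Step 1: $PQ\not\equiv t^n \pmod\varpi$.* Let $\Lambda_V=\Lambda_1\oplus\Lambda_2$ be an orthogonal decomposition, of ranks $n_1,n_2$. Let $x=x_1\oplus x_2$ with $x_1\in GL(\Lambda_1)$. Then
$$\phi_n(x)=\phi_{n_2}(x_2).\tag{9}$$
This is the usual cancellation law for local densities. To see it, write $X=(X_1,X_2)$ and fix an integral $X_1$ with $X_1X_1^*=x_1$. The condition $X_2X_1^*=0$ confines $X_2$ to $\operatorname{Hom}((X_1^*\Lambda_1)^\perp,\Lambda_2)$, with unit Jacobian. The lattice $(X_1^*\Lambda_1)^\perp$ is self-dual of rank $n_2+k$. All unimodular $x_1$ are congruent under $GL(\Lambda_1)$, so (9) holds up to a constant. Taking $x=1$ shows that the constant is one.

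An orbital integral of $\phi_n$ is a weighted count of $x$-stable self-dual lattices modulo $T_x$. Each such lattice splits uniquely into a part on which $x$ is invertible and a part on which it is topologically nilpotent. The cross-resultants are units, so by (9) both (1) and (2) factor accordingly.

For the invertible part, the identity is independent of $k$. It is the ordinary fundamental lemma, and is contained in [L2]. For the other part it holds by induction, since $n_2<n$.

*Step 2: the general case.* Let $f_0$ and $f_0'$ be the scaled lattice functions with $\phi_{f_0}=\phi_n$ and $\phi_{f_0'}=\phi_a\otimes\phi_b$. Both are fixed by $\mathcal F$. Let $f'$ be a transfer of $f_0$, and put $h=f'-f_0'$. We must show that $SO(\cdot\,;\phi_h)=0$.

Let $N\subset I'$ be the subspace with vanishing stable orbital integrals. It is $SL_2(F)$-stable by Lemma 3. By Proposition 8, for any $h_1\in\mathcal S(M')$,
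$$\Phi_{h_1}\in N\iff SO(\cdot\,;\phi_{h_1})=0.$$
By Theorem A(2), $\mathcal Ff'$ is also a transfer of $f_0$. So by (6), the class of $\Phi_h$ in $I'/N$ is fixed by $w$.

Let $T(P,Q)$ be the sum of the roots of $PQ$. Translating $\Phi_h$ by a scalar $t\in F$ corresponds to multiplying $SO(\cdot\,;\phi_h)$ by $\psi(tT)$. By Step 1, $SO(\cdot\,;\phi_h)$ is supported where $T\in\varpi\mathcal O_F$. So the class of $\Phi_h$ is fixed by $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ for all $t\in\varpi^{-1}\mathcal O_F$.

These matrices and $w$ generate $SL_2(F)$. Hence $(\psi(tT)-1)\,SO(\cdot\,;\phi_h)=0$ for every $t\in F$. So $SO(\cdot\,;\phi_h)$ vanishes where $T\ne0$, which is almost everywhere. ∎
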